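# Counting graphs with irregular degrees and forbidden edges at every density

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove an asymptotic formula for the number of graphs, and of bipartite graphs, with given degrees and forbidden edges. The hypotheses are a robust form of the Erdős–Gallai condition and the requirement that the few largest degrees carry a vanishing share of the edges. The degrees may have different orders of magnitude, and the average degree may be anything from constant to linear. The formula covers power laws with every exponent greater than 2, all sequences with $m$ edges and maximum degree $o(\sqrt m)$, and forbidden graphs of linear degree. We also determine the probability of any fixed pattern of edges and non-edges with relative error $O(1/m)$.

## 1. Introduction

Let $H=(V,E)$ be a simple graph on $n$ vertices and let $d=(d_u)_{u\in V}$ be a vector of positive integers. Write $N(H,d)$ for the number of *$d$-factors* of $H$, that is, spanning subgraphs with degree sequence $d$. For $H=K_n-L$ this counts graphs with degrees $d$ and forbidden edges $L$. Subgraph probabilities in a random graph with given degrees are ratios of such numbers.

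Call $d(S)=\sum_{u\in S}d_u$ the *mass* of $S$. Put $M=d(V)$ and $\Delta=\max d_u$, and let $\Delta_L$ be the maximum degree of $L$. Let $D(j)$ be the sum of the $j$ largest degrees, extended piecewise linearly to a concave function on $[0,\infty)$. Set
$$\rho_{uv}=\frac{d_ud_v}{M},\qquad \eta=\frac{D(\lceil\log^2M\rceil)}{M}.$$
For example, $\eta\to0$ whenever $\Delta=o(M/\log^2M)$.

The *β-model* is the random subgraph $G_p$ of $H$ with independent edges, edge odds $p_{uv}/(1-p_{uv})=e^{\beta_u+\beta_v}$, and expected degrees $d$ [CDS].

### Previous results

Asymptotic formulas for $N(K_n,d)$ are known in several separate regimes.

* **Sparse.** McKay and Wormald [MW91] treat $\Delta=o(M^{1/3})$. Burstein and Rubin [BR] give an expansion scheme for bidegree sequences with degrees below the square root of the number of edges.
* **Heavy-tailed.** Gao and Wormald [GW] treat power laws $d_i\le C(n/i)^{1/(\tau-1)}$ with $\tau>1+\sqrt3$, and a shorter-tailed variant with $\tau>5/2$. Their general hypothesis forces $\Delta=o(M^{3/5})$ and $D(\Delta)=o(M)$.
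* **Nearly regular.** All densities are covered by [MW90, MW91] and Liebenau and Wormald [LW].
* **Comparable degrees.** Barvinok and Hartigan [BH] assume $\delta\le p_{uv}\le1-\delta$. Isaev and McKay [IM] obtain a full expansion for dense hosts when $|\beta_u-\beta_v|=O(1)$ and the average degree is at least a power of $n$.

Bipartite analogues appear in [BH, LW2, GHIM]. For $d\equiv1$ there is McCullagh's determinantal formula for permanents [McC] (see also [DW], and [Yi] for hafnians). For general sequences, Mehrdad [Meh] determines $\log N(K_n,d)$ to within $O(n\log^2n)$, and notes that asymptotics for irregular sequences of intermediate density remain open.

For subgraph probabilities, Larkin, McKay and Tian [LMT], improving Gao and Ohapkin [GO], obtain a relative error $O(D(\Delta+\Delta_L)/M)$ for one edge, with refinements that depend on the edge. This error accumulates over the edges of a subgraph, so it does not yield an enumeration.

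### New results

We treat two cases together. In the *generic case*, $M$ is even. In the *bipartite case*, $H$ has sides $V_1,V_2$ of equal mass, and $\sigma\in\{\pm1\}^V$ records the side.

For $K\ge2$ and $S,T\subseteq V$ put
$$\operatorname{cap}(S,T)=\sum_{u\in S}\ \sum_{v\in T:\,uv\in E}\min(1,K\rho_{uv}).$$
Call $(H,d)$ **$K$-robust** if
$$\operatorname{cap}(S,V\setminus T)-d(S)+d(T)\ \ge\ \frac{d(S)+d(T)}K \tag{1}$$
whenever $d(S)+d(T)\le M$. In the bipartite case we require (1) only for $S,T$ contained in opposite sides with $d(S)+d(T)\le M/2$. Theorem 3 gives simple criteria for robustness.

Let $E_u$ be the set of edges at $u$. A *weighting* is a vector $q\in(0,1)^E$ with $\sum_{e\in E_u}q_e=d_u$ for all $u$. Let $\mu_u$ be the maximum-entropy law of a random $d_u$-subset $X_u\subseteq E_u$ with inclusion probabilities $q_e$, and let $\mathcal H_u(q)$ be its entropy. With $h$ the binary entropy function, the *Bethe entropy* is
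$$B(q)=\sum_u\mathcal H_u(q)-\sum_eh(q_e).$$

Put $w_e=q_e(1-q_e)$ and $s_u=\sum_{e\in E_u}w_e$. Let $W_{uv}$ be the sum of $w_e$ over edges joining $u$ and $v$, and let $A_{uv}=W_{uv}/\sqrt{s_us_v}$. Define
$$\Psi(q)=-\frac12\sum_{e=uv}\frac{w_e^2}{s_us_v}+\begin{cases}\log2-\frac12\log\det(I+A)&\text{(generic)},\\[2pt] \frac12\log\big(2\pi\sum_us_u\big)-\frac12\log\det{}'(I+A)&\text{(bipartite)},\end{cases} \tag{2}$$
where $\det'$ omits the zero eigenvalue.

**Theorem 1.** For every $K$ there is $\eta_0>0$ with the following property. If $(H,d)$ is $K$-robust and $\eta\le\eta_0$, then $B$ is strictly concave, it has a maximiser $q$, and
$$N(H,d)=\exp\big(B(q)+\Psi(q)+O_K(\eta^{1/3})\big).$$

**Theorem 2.** Under the same hypotheses, let $G$ be a uniformly random $d$-factor of $H$. For $X\subseteq F\subseteq E$,
$$\mathbb P(G\cap F=X)=\big(1+O_{K,|F|}(1/M)\big)\frac{\prod_u\mu_u(X_u\cap F=X\cap E_u)}{\prod_{e\in X}q_e\prod_{e\in F\setminus X}(1-q_e)}. \tag{3}$$
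Moreover, the odds of each edge in $G$ equal its odds in the β-model up to a factor $1+O_K(\Delta/M)$.

**Theorem 3.** Fix $0<\varepsilon<1/2$ and let $\eta\le\varepsilon/8$. Each of the following implies $K$-robustness for some $K=K(\varepsilon)$.

(a) $H=K_n$, $D(\Delta)\le(1-\varepsilon)M$, and, with $d_1\ge\dots\ge d_n$,
$$(1+\varepsilon)\sum_{i\le k}d_i\le k(k-1)+\sum_{i>k}\min(d_i,k)\qquad(1\le k\le n).$$

(b) $H=K_n-L$ and $D(\Delta+\Delta_L)\le(\frac12-\varepsilon)M$.

(c) $H$ is a complete bipartite graph minus $L$, and for $i=1,2$ the $\Delta_i+\Delta_{L,i}$ largest degrees outside $V_i$ sum to at most $(\frac12-\varepsilon)M/2$. Here $\Delta_i$ and $\Delta_{L,i}$ are the maxima over $V_i$.

**Corollary 4.** Let $H=K_n-L$ with $D(\Delta+\Delta_L)=o(M)$. Then
$$N(H,d)\sim\sqrt2\,e^{1/4}\exp(\max B).$$
If also $\Delta=o(\sqrt M)$, then
$$N(H,d)\sim\sqrt2\,e^{1/4}\exp\Big(\sum_eh(p_e)\Big)\prod_u\mathbb P\big(\deg_{G_p}(u)=d_u\big).$$

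The corollary contains the whole range of [GW]. It covers power laws with every $\tau>2$ and any $L$ with $\Delta_L=o(n)$, because there $\Delta=o(n)$ and $D(j)=o(n)$ for $j=o(n)$. Condition (a) covers dense sequences as well. For instance, for $d$-regular graphs with $1\le d\le n/2$, symmetry gives $q_e=d/(n-1)$, and Theorem 1 recovers the formula of [MW90, MW91, LW] in a single argument.

The results also give asymptotic probabilities for large subgraphs. Let $X,Y,L$ be edge-disjoint with $\deg X\le d$, and suppose $D(\Delta+\Delta_L+\Delta_Y)=o(M-2|X|)$. After deleting vertices of degree zero, Corollary 4 evaluates both terms of
$$\mathbb P(X\subseteq G,\ G\cap Y=\emptyset)=N(H-X-Y,\,d-\deg X)/N(H,d).$$
Here $X$ may contain a constant fraction of all the edges.

We do not treat sparse hosts, $\Delta$ of order $M$, or sequences near the Erdős–Gallai boundary. Within its own range, [IM] has a smaller error term and permits weaker expansion of the host.

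### Method

A weighted switching shows that two nearby counting problems have comparable answers (§4). A coupling improves this to a relative accuracy $o(1/M)$ (§5). That is precise enough to integrate along a path of weighted models ending at the perfect matchings of a complete graph (§6).

The normalisation we use comes from the loop calculus of Chertkov and Chernyak [CC]. Determinantal corrections to the Bethe approximation appear for graph covers in [MT], and concavity for permanents is due to Vontobel [V]. Contraction on shrinking families of nearby problems was used in [LW], and couplings that move a degree discrepancy were used in [CG].

From now on $c,C>0$ and all implicit constants depend only on $K$, and $\eta$ is sufficiently small. Since $1/M\le\Delta/M\le\eta$, the number $M$ is large. We put $\theta=\eta^{1/3}$ and $o_e=q_e/(1-q_e)$. For a vector $\lambda$ we write $\lambda^X=\prod_{e\in X}\lambda_e$ and $\lambda(X)=\sum_{e\in X}\lambda_e$.

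## 2. Sampling a set of fixed size

For positive weights $\lambda$ on a finite set $I$, let $\Lambda_j(I)=\sum_{X\subseteq I,\,|X|=j}\lambda^X$. For $0<d<|I|$ consider the law $\mu(X)=\lambda^X/\Lambda_d(I)$ on $d$-subsets. We use two standard facts.

* Every $q\in(0,1)^I$ with sum $d$ is the vector of inclusion probabilities of exactly one such law, and this law maximises entropy [CDL]. As in any exponential family, $\lambda$ (defined up to scaling) depends smoothly on $q$. On sum-zero directions, the entropy has gradient $-\log\lambda$, and its Hessian is minus the inverse of the covariance matrix.
* For $J\subseteq I$, the variable $|X\cap J|$ is distributed as a sum of independent Bernoulli variables. This holds because elementary symmetric polynomials are real stable [BBL].

Let $s=\sum w_e$. If $|X|\le d$, then $q(I\setminus X)\ge\sum_{e\in X}(1-q_e)$. The two sides add up to at least $s$, so
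$$q(I\setminus X)\ge s/2. \tag{4}$$

Let $\xi_e=\mathbf 1_{e\in X}$ and $\chi_{ef}=-\operatorname{Cov}(\xi_e,\xi_f)$ for $e\ne f$. Since $|X|$ is fixed, $\sum_{f\ne e}\chi_{ef}=w_e$. The next lemma is a quantitative form of an estimate of Hájek [Há].

**Lemma 5.** Always $\chi_{ef}>0$. For large $s$, $\chi_{ef}=(1+O(1/s))\,w_ew_f/s$.

*Proof.* Let $X,X'$ be independent samples and $U=X\triangle X'$. Given $U$, the set $X\setminus X'$ is a uniformly random half of $U$. Since $\operatorname{Cov}(\xi_e,\xi_f)=\frac12\mathbb E(\xi_e-\xi'_e)(\xi_f-\xi'_f)$, we get
$$\chi_{ef}=\tfrac12\,\mathbb P(e,f\in U)\ \mathbb E\Big[\frac1{|U|-1}\ \Big|\ e,f\in U\Big]>0 .$$
The law of $(\xi_e,\xi_f)$ is within $O(\chi_{ef})$ of the product of its marginals. Hence $\mathbb P(e,f\in U)=4w_ew_f+O(\chi_{ef})$.

Condition on values of $\xi_e,\xi_f,\xi'_e,\xi'_f$ for which $e,f\in U$. The remaining parts of $X,X'$ are independent samples of the same kind. Their inclusion probabilities are within $O(1)$ of $q$ in $\ell^1$, since fixing one coordinate changes the others by at most 1 in total.

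So $R=|U|-1\ge1$ has conditional mean $\bar R=2s+O(1)$. Its variance is $O(s)$, because the covariance of two indicators of $U$ is bounded by a constant times the sum of the corresponding $\chi$'s of the two samples. Given $X'$, the Bernoulli sum $|X\setminus X'|$ has mean at least $s/2-O(1)$ by (4). Chernoff's bound gives $\mathbb P(R\le s/4)\le e^{-\Omega(s)}$.

The identity
$$\frac1R=\frac1{\bar R}-\frac{R-\bar R}{\bar R^2}+\frac{(R-\bar R)^2}{\bar R^2R}$$
now gives $\mathbb E(1/R)=1/(2s)+O(s^{-2})$. Substitute this above and solve for $\chi_{ef}$. ∎

## 3. Good weightings

In §§3–6, $H$ may be a loopless multigraph. Its *cover* has nodes $(u,+)$ and $(u,-)$, each of mass $d_u$. Each edge $e=uv$ gives two cover edges $(u,\pm)(v,\mp)$ of weight $w_e$. In the generic case all nodes form one *class*. In the bipartite case there are two classes, and the class of $(u,\epsilon)$ is determined by $\epsilon\sigma_u$.

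A weighting $q$ is **$K$-good** if it satisfies the following two conditions.

* **(G1)** For all $u,v$, the sum of $o_e$ over the edges joining $u$ and $v$ is at most $K\rho_{uv}$.
* **(G2)** For every real function $f$ on a class,
$$\sum_{\text{cover edges }xy}w_{xy}\big(f(x)-f(y)\big)^2\ge K^{-1}\min_{t\in\mathbb R}\sum_xd_x\big(f(x)-t\big)^2 .$$

Applying (G2) to the indicator of a node gives $d_u/(2K)\le s_u\le d_u$. Also by (G2), all eigenvalues of $A$ have modulus at most $1-1/K$, apart from a simple eigenvalue $1$ and, in the bipartite case, a simple eigenvalue $-1$.

Let $\lambda_{ue}$ be the weights of $\mu_u$, scaled so that $\lambda_u(E_u)=o(E_u)$. For $e=uv$ put $a_e=\lambda_{ue}\lambda_{ve}/o_e$. For a pair $\tau=(F,k)$ with $F\subseteq E$ and $k\in\mathbb Z^V$, define
$$N(\tau)=\sum_{G\subseteq E\setminus F,\ \deg G=k}a^G,\qquad Z(\tau)=\frac{N(\tau)}{\prod_u\Lambda_{k_u}(E_u\setminus F)\prod_{e\notin F}(1-q_e)}, \tag{5}$$
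where the factor at $u$ uses the weights $\lambda_u$. Write $Z(q)=Z(\emptyset,d)$. Sections 3–6 prove the following.

**Proposition 6.** If $q$ is $K$-good, then $Z(q)=\exp(\Psi(q)+O(\theta))$. Moreover, (3) holds for a random $d$-factor $G$ chosen with probability proportional to $a^G$.

Fix a $K$-good $q$. A vertex $u$ is *touched* by $(F,k)$ if it meets $F$ or $k_u\ne d_u$. The pair is *small* if $0\le k\le d$ and it touches at most $2\log^2M$ vertices. The touched vertices then have mass at most $2\eta M$. By (G1), the edges from any vertex $u$ to touched vertices have total odds $O(\eta d_u)$.

For $e\in E_u\setminus F$, let $m_u(e)$ be the inclusion probability of $e$ in a sample of size $k_u$ from $E_u\setminus F$ with weights $\lambda_u$. If $u$ is untouched, then $m_u(e)=q_e$. We write $O^*(x)$ for $O(r^Cx)$, where $r=|F|+2$.

**Lemma 7.** Let $(F,k)$ be small and $u\in V$.

(a) For the law $\mu_u$ we have $\chi_{ef}=(1+O(\theta))w_ew_f/s_u$. Also
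$$\lambda_{ue}/o_e=1+O\big(\max_{f\in E_u}q_f/d_u\big)=1+O(\Delta/M).$$

(b) Let $J$ be $E_u\setminus F$ with at most one further edge removed. Then $\Lambda_j(J)\asymp(d_u/j)\Lambda_{j-1}(J)$ for $1\le j\le d_u$. Moreover, $m_u(e)\ge cq_ek_u/d_u$ and $1-m_u(e)\ge c(1-q_e)$.

(c) Suppose $k_u\ge d_u-\deg_Fu$, and put $c_u=d_u-k_u-q(F\cap E_u)$. Then
$$m_u(e)=q_e-\frac{w_e}{s_u}\big(c_u+O^*(\theta)\big).$$
If $k_u\ge1$, then also $m_u(e)/k_u=(1+O^*(\theta))\,q_e/d_u$.

*Proof.* We drop the subscript $u$ from $d,k,s,m,\lambda$. We use the identities
$$j\Lambda_j(J)=\sum_{X\subseteq J,\ |X|=j-1}\lambda^X\lambda(J\setminus X),\qquad \frac{m(e)}{1-m(e)}=\lambda_e\frac{\Lambda_{k-1}(E_u\setminus F\setminus e)}{\Lambda_k(E_u\setminus F\setminus e)}. \tag{6}$$
We first prove (c) and the estimate for $\chi$.

*Case $d\le1/\theta$.* Temporarily scale so that $\lambda(E_u)=d$. Applying (6) with $F=\emptyset$ and $k=d$ gives $\lambda_e\le o_e\le K\eta d$. Thus every relevant $\lambda(J\setminus X)$ in (6) equals $d(1+O(\eta d))$. Using (6) for both $m(e)$ and $q_e$ gives
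$$m(e)=(1+O(\eta d))\,q_ek/d .$$
We also have $w_e/s=(1+O(\eta d))q_e/d$, $c_u=d-k+O(\eta d)$ and $\eta d^2\le\theta$. This proves (c). Taking $F=\{f\}$ and subtracting the estimates for $k=d$ and $k=d-1$ gives the estimate for $\chi_{ef}$.

*Case $d>1/\theta$.* The estimate for $\chi$ follows from Lemma 5. Suppose $r<\sqrt d$, and fix the coordinates of $F\cap E_u$ one at a time, with $d-k$ of them equal to 1. By Lemma 5, fixing $\xi_f=i$ changes the inclusion probability of $e$ by
$$-(1+O(1/d))\,w'_e(i-q'_f)/s',$$
where primes denote current values. Each step therefore changes every $w'_e$ by a factor $1+O(1/d)$. Summing the changes gives $m(e)=q_e-(w_e/s)(c_u+O(r^2/d))$, and both parts of (c) follow. The subcase $r\ge\sqrt d$ is handled at the end.

*The rest of (a).* Exchanging $e$ and $f$ in a sample shows that
$$\frac{\lambda_e}{\lambda_f}=\frac{q_e(1-q_f)+\chi_{ef}}{q_f(1-q_e)+\chi_{ef}}=\frac{o_e}{o_f}\cdot\frac{1+O(q_f/d)}{1+O(q_e/d)}.$$
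By our normalisation and (G1), this proves (a).

*Part (b).* By (a), (4) and (G1), we have $\lambda(J\setminus X)\asymp d$ whenever $|X|<d$. Now (6) gives the first claim and shows that $m(e)$ has odds $\asymp o_ek/d$. The two inequalities follow.

*The remaining subcase.* If $r^2\ge d>1/\theta$, then any quantity polynomial in $r$ and $d$ is $O^*(\theta)$. The odds estimate gives
$$|m(e)-q_e|=O(q_e)=O\big((1+o_e)w_e\big)=O(d^2w_e/s),$$
which suffices for (c). ∎

Let $\Sigma=\operatorname{diag}(s_u)$ and $Q=\Sigma+W$. In the generic case put $\hat A=A$, and call every vector *balanced*. In the bipartite case put $\hat A=A+\psi\psi^T$, where $\psi_u=\sigma_u(s_u/\sum_vs_v)^{1/2}$, and call $z$ balanced if $\sigma\cdot z=0$. Define
$$Y=\Sigma^{-1/2}(I+\hat A)^{-1}\Sigma^{-1/2}.$$
Then $QYz=z$ for every balanced $z$.

**Lemma 8.** All entries of $Y-\Sigma^{-1}$ are $O(1/M)$. Hence $\|Yz\|_\infty=O(\max_u|z_u|/d_u)$. The same holds if $w$ is replaced by weights within a constant factor of $w$.

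*Proof.* We have $\hat A_{uv}=O(\sqrt{d_ud_v}/M)$, so row $u$ of $\hat A$ has Euclidean norm $O(\sqrt{d_u/M})$. Now use $\|(I+\hat A)^{-1}\|_2=O(1)$ in the identity $(I+\hat A)^{-1}=I-\hat A+\hat A(I+\hat A)^{-1}\hat A$. ∎

**Lemma 9.** Let $(x_i)$ be a stationary finite Markov chain with kernel $P$ and law $\pi$. Suppose $\langle f,(I-P)f\rangle_\pi\ge c\operatorname{Var}_\pi f$ for all $f$. If $f,g\le C$ are probability densities with respect to $\pi$, then $\mathbb E f(x_0)g(x_j)\ge\frac12$ for some $j\le\ell(c,C)$.

*Proof.* Let $P'=(I+P)/2$. If $g_0$ has mean zero, then
$$\|P'g_0\|^2\le\|g_0\|^2-\tfrac12\langle g_0,(I-P)g_0\rangle\le(1-c/2)\|g_0\|^2 .$$
Hence $\langle f,P'^\ell g\rangle\ge\frac12$ for a bounded $\ell$. Finally, $P'^\ell$ is an average of $P^0,\dots,P^\ell$. ∎

## 4. A weighted switching

A **state** is a pair $\tau=(F,k)$ with $|F|\le\frac12\log^2M$, $d-\deg F\le k\le d$ and $N(\tau)>0$. A *neighbour* of $\tau$ is a pair $(F,k')$ such that $k'\ge0$ is balanced, $d-\deg F\le k'\le d$ and $\|k-k'\|_1=2$.

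**Lemma 10.** Every neighbour $\tau'$ of a state $\tau$ is a state, and $Z(\tau')\asymp Z(\tau)$.

*Proof.* All pairs used below touch at most $\log^2M+O(1)$ vertices. We claim that
$$N(F,k')\asymp\frac{d_ud_v}{k'_uk'_v}\,N(F,k)\qquad\text{if } 0\le k\le k'=k+\mathbf 1_u+\mathbf 1_v\le d, \tag{7}$$
where $u,v$ lie on opposite sides in the bipartite case. By Lemma 7(b), this says $Z(F,k')\asymp Z(F,k)$. The claim suffices, since a change $\mathbf 1_u-\mathbf 1_v$ can be made by subtracting $\mathbf 1_v+\mathbf 1_y$ and adding $\mathbf 1_u+\mathbf 1_y$ for a suitable untouched $y$.

*A Markov chain.* Fix a graph $G$ counted by $N(F,k)$. Direct the cover edges over each $e\notin F$ as follows:

* if $e\notin G$, from the $+$ end to the $-$ end, with weight $q_e$;
* if $e\in G$, from the $-$ end to the $+$ end, with weight $1-q_e$.

At an untouched vertex $x$,
$$\sum_{e\in E_x\setminus G}q_e=\sum_{e\in E_x\cap G}(1-q_e)\in[s_x/2,\,d_x]$$
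by (4). So in-weight equals out-weight at both nodes over $x$.

Restrict to the class of $(u,+)$, merge its touched nodes into a single node $*$, and delete loops. In-weight then equals out-weight at $*$ too. Hence the random walk along the weighted arcs has stationary law $\pi$ proportional to out-weight. We have $\pi(x)\asymp d_x/M$ for $x\neq *$, and $\pi(*)=O(\eta)$. Every arc over $e$ has weight at least $w_e$, so (G2) gives the hypothesis of Lemma 9.

*Forward switchings.* For untouched $y$, give the node $(y,-)$ the total $q$-weight of the edges $uy\notin G$. By (4) these weights sum to $\asymp d_u$. By (G1) their normalised density $f$ with respect to $\pi$ is bounded. Define $g$ in the same way on untouched nodes $(z,+)$, using the edges $vz\notin G$. Lemma 9 gives $j=O(1)$ with $\mathbb Ef(x_0)g(x_j)\ge\frac12$. Necessarily $j\ge1$.

The stationary walk $x_0,\dots,x_j$ visits $*$ with probability $O(\eta)$. The probability that it avoids $*$ but repeats a vertex of $H$ is also $O(\eta)$. Indeed, consecutive vertices differ, and a step from a $+$ node reaches $x\ne*$ with probability $O(\pi(x))$ by (G1). This bound persists for one more step by stationarity. Discarding both events leaves an expectation of at least $\frac14$.

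Call a $u$–$v$ trail a *switching* of $G$ if it alternates between $E\setminus(F\cup G)$ and $G$, begins and ends outside $G$, and has between 2 and $\ell+1$ interior vertices, all distinct and untouched. Give it the weight
$$\omega_G=\prod_{e\text{ on the trail}}|\mathbf 1_{e\in G}-q_e|\Big/\prod_{x\text{ interior}}d_x .$$
The bound on the expectation says that the switchings of $G$ have total weight at least $c\,d_ud_v/M$.

*Backward switchings.* Flipping the edges of a switching gives a graph $G'$ counted by $N(F,k')$. Since $a_e\asymp o_e$, we have $a^G\omega_G\asymp a^{G'}\omega_{G'}$.

For fixed $G'$, the trails that can arise have total $\omega_{G'}$-weight $O(k'_uk'_v/M)$. To see this, fix the length. The first and last edges lie in $G'$, so there are at most $k'_uk'_v$ choices for them. Proceed backwards from $v$ as far as the third edge. Each sum over the next edge at a vertex $x$, divided by $d_x$, is at most 1. The second edge now has known ends $x,y$ and is not in $G'$. Its total weight divided by $d_xd_y$ is at most $K/M$.

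Double counting proves the lower bound in (7).

*The upper bound.* By (G1), $\sum_{e=uy}a_e=O(\rho_{uy})$. Deleting an edge at $u$ therefore gives
$$k'_uN(F,k')\le C\sum_y\rho_{uy}N(F,k+\mathbf 1_v-\mathbf 1_y).$$
The term $y=v$ is $O(d_uN(F,k))$. For $y\ne v$, deleting an edge at $v$ gives
$$(k_v+1)N(F,k+\mathbf 1_v-\mathbf 1_y)\le C\sum_z\rho_{vz}N(F,k-\mathbf 1_y-\mathbf 1_z)\le C'd_vN(F,k),$$
where the last step uses the lower bound just proved. Since $k'_v\le\min(d_v,2(k_v+1))$, (7) follows. ∎

## 5. Edge probabilities to second order

Let $\tau=(F,k)$ be a state with $|F|+1\le\frac12\log^2M$. Let $\mathbb P_\tau$ be the law proportional to $a^G$ on the graphs counted by $N(\tau)$. For $e=uv\notin F$ and $i\in\{0,1\}$, put $\tau^{e,i}=(F+e,\ k-i\mathbf 1_u-i\mathbf 1_v)$. By (5),
$$\mathbb P_\tau(\mathbf 1_{e\in G}=i)=\nu_i(e)\frac{Z(\tau^{e,i})}{Z(\tau)}, \tag{8}$$
where
$$\nu_1(e)=\frac{m_u(e)m_v(e)}{q_e},\qquad \nu_0(e)=\frac{(1-m_u(e))(1-m_v(e))}{1-q_e}.$$
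Terms with $\nu_1=0$ are omitted throughout.

Put $\kappa_e=w_e/(s_us_v)=O(1/M)$. Lemma 7(c) gives
$$\nu_0+\nu_1=1+\frac{(m_u(e)-q_e)(m_v(e)-q_e)}{w_e}=1+\kappa_ec_uc_v+O^*(\theta/M),\qquad\nu_1=q_e+O^*(\eta). \tag{9}$$
By (8), (9) and Lemma 10, each $\tau^{e,i}$ with $\nu_i>0$ is a state, and $Z(\tau^{e,i})\asymp Z(\tau)$.

We use two random moves on states.

* **Reveal$(e)$:** move to $\tau^{e,i}$ with probability $\mathbb P_\tau(\mathbf 1_{e\in G}=i)$.
* **Pick$(u)$**, for $k_u\ge1$: choose $e\in E_u\setminus F$ with probability $\mathbb P_\tau(e\in G)/k_u$, and move to $\tau^{e,1}$.

By (8) and Lemma 7(b),
$$\mathbb P(\text{Reveal}(e)\text{ gives }0)\ge c(1-q_e),\qquad \mathbb P(\text{Pick}(u)\text{ chooses }e=uv)\ge cq_e/d_u\ \text{ for untouched }v. \tag{10}$$

### An almost harmonic function

For $e=uv$ define
$$\zeta_u=\frac1{s_u}\sum_{f\in E_u}w_f\kappa_f,\qquad\Gamma=\Sigma^{-1}-Y+\operatorname{diag}(\zeta),\qquad\gamma_e=\tfrac12(\Gamma_{uu}+2\Gamma_{uv}+\Gamma_{vv})-\kappa_e,$$
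$$t_u=\sum_{f\in E_u}w_f(1-2q_f)\gamma_f,\qquad b=-Yt .$$
By Lemma 8, all entries of $\zeta,\Gamma,\gamma,b$ are $O(1/M)$. The vectors $t$ and $\mathbf c=(c_u)$ are balanced, and $\|\mathbf c\|_1\le2|F|$. Put
$$\Phi(\tau)=\tfrac12\mathbf c^T\Gamma\mathbf c+b\cdot\mathbf c-\sum_{f=xz\in F}(\kappa_fc_xc_z+w_f\gamma_f)+\sum_{\{f,f'\}\subseteq F,\ f\parallel f'}\kappa_fw_{f'} .$$
The last sum is over unordered pairs of distinct parallel edges; its summand is symmetric in $f,f'$. Note that $\Phi=O^*(1/M)$. Let $\varphi(\tau)=e^{\Phi(\tau)}/Z(\tau)$.

**Lemma 11.** If $\tilde\tau$ is obtained from $\tau$ by either move, then $\mathbb E\varphi(\tilde\tau)=(1+O^*(\theta/M))\varphi(\tau)$.

*Proof.* Put $g_u=(\Gamma\mathbf c+b)_u-\sum_{f=uz\in F}\kappa_fc_z$. Passing to $\tau^{e,i}$ adds $y=i-q_e$ to both $c_u$ and $c_v$. So the increment of $\Phi$ is exactly
$$\Phi_{e,i}=y\big(g_u+g_v-\kappa_e(c_u+c_v)\big)+(y^2-w_e)\Big(\gamma_e-\sum_{f\in F,\,f\parallel e}\kappa_f\Big)-\kappa_ec_uc_v. \tag{11}$$
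This is $O^*(1/M)$, so we may replace $e^{\Phi_{e,i}}$ by $1+\Phi_{e,i}$. In this proof, $\approx$ means equality up to $O^*(\theta/M)$.

*Reveal.* By (8), we must show that $\sum_i\nu_i(1+\Phi_{e,i})\approx1$. If $i$ is Bernoulli$(q_e)$, then $y$ and $y^2-w_e$ have mean zero. Hence (9) and (11) give $\sum_i\nu_i\Phi_{e,i}\approx-\kappa_ec_uc_v$. This cancels the corresponding term of $\nu_0+\nu_1$.

*Pick.* We must show that $\sum_{e\in E_u\setminus F}(\nu_1(e)/k_u)(1+\Phi_{e,1})\approx1$. The numbers $m_u(e)/k_u$ sum to exactly 1, and each equals $(1+O^*(\theta))q_e/d_u$.

For $e=uv$, the factor $m_v(e)/q_e$ equals 1 unless $v$ is one of at most $2|F|$ touched vertices. In that case it equals $1-(1-q_e)(c_v+O^*(\theta))/s_v$. Since $W_{uv}/(d_us_v)=O(1/M)$,
$$\sum_e\frac{\nu_1(e)}{k_u}\approx1-\frac{s_u}{d_u}\sum_{e=uv\notin F}\kappa_ec_v. \tag{12}$$

Next consider $\sum_e(\nu_1(e)/k_u)\Phi_{e,1}$. The edges from $u$ to touched vertices have total weight $O^*(\eta)$, whether weighted by $\nu_1(e)/k_u$ or by $q_e/d_u$. So we may sum over all of $E_u$ with weights $q_e/d_u$, using the form that (11) takes for untouched $v$. This gives
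$$\sum_e\frac{\nu_1(e)}{k_u}\Phi_{e,1}\approx\frac1{d_u}\sum_{e=uv\in E_u}w_e\big(g_u+(\Gamma\mathbf c+b)_v-\kappa_ec_u+(1-2q_e)\gamma_e\big)$$
$$=\frac1{d_u}\Big(\big(Q(\Gamma\mathbf c+b)\big)_u-s_u\sum_{f=uz\in F}\kappa_fc_z-s_u\zeta_uc_u+t_u\Big).$$
Now $Qb=-t$, and $QY\mathbf c=\mathbf c$ gives
$$(Q\Gamma\mathbf c)_u=s_u\sum_{e=uv\in E_u}\kappa_ec_v+s_u\zeta_uc_u+\sum_vW_{uv}\zeta_vc_v .$$
The last sum is $O^*(\eta d_u/M)$. Therefore
$$\sum_e\frac{\nu_1(e)}{k_u}\Phi_{e,1}\approx\frac{s_u}{d_u}\sum_{e=uv\notin F}\kappa_ec_v,$$
which cancels the correction in (12). ∎

### Coupling

**Lemma 12.** If $\tau,\tau'$ are neighbouring states with $|F|\le\frac14\log^2M$, then $\varphi(\tau)/\varphi(\tau')=1+O^*(\theta/M)$.

*Proof.* Write $k-k'=\epsilon\mathbf 1_u+\epsilon'\mathbf 1_{u'}$. We regard $(u,\epsilon)$ and $(u',\epsilon')$ as two *defects*, and use two operations on the pair of states.

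A *single step* acts on a defect $(x,\epsilon)$. Perform Pick$(x)$ in the copy with larger degree at $x$, obtaining $e=xy$. Then perform Reveal$(e)$ in the other copy. If the result is 0, the defect moves to $(y,-\epsilon)$. Otherwise it stays. By (10), it moves to a given untouched vertex $y$ with probability at least $cW_{xy}/s_x$.

A *double step* acts on defects of opposite signs at vertices $x\ne x'$. Perform Pick$(x)$ and Pick$(x')$, each in the copy with larger degree at that vertex. If the two chosen edges differ, reveal each of them independently in the other copy.

We couple the two picks so that, for untouched $v$, each pair $e=xv$, $e'=x'v$ occurs with probability at least
$$c\,\frac{q_e}{d_x}\,\frac{q_{e'}}{d_{x'}}\,\frac M{d_v}.$$
For small $c$ such a coupling exists, because by (G1) these numbers have row and column sums below the marginals in (10). If such a pair occurs and both reveals give 0, the two states become equal.

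After either operation the states have the same set $F$, and they are equal or neighbouring.

We next make them equal with probability at least $c$ in boundedly many steps. Let $P$ be the $w$-weighted random walk on the class of $(u,\epsilon)$, with stationary law $\pi$. This class contains $(u',-\epsilon')$, since $k-k'$ is balanced. By (G1), the densities
$$f=P((u,\epsilon),\cdot)/\pi,\qquad g=P((u',-\epsilon'),\cdot)/\pi$$
are bounded. Choose $j$ by Lemma 9. Walks $x_0,\dots,x_j$ that meet a touched vertex or repeat a vertex have probability $O(\eta)$. The other walks thus contribute at least $\frac14$ to $\mathbb Ef(x_0)g(x_j)$.

Apply $j$ single steps to the first defect and then one double step. Stop early if a single step fails to move the defect or makes the states equal. The parity of $j$ ensures that the signs are opposite at the double step.

Consider one of the remaining walks. The probability that the single steps visit $x_0,\dots,x_{j-1}$, and that the double step merges the states at the vertex of $x_j$, is at least
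$$c\,\pi(x_0)f(x_0)P(x_0,x_1)\cdots P(x_{j-1},x_j)\,g(x_j).$$
Summing over walks, the final states $\tilde\tau,\tilde\tau'$ are equal with probability at least $c$. At most $\ell'=O(1)$ edges have been added to $F$.

Let $\delta_i$ be the maximum of $|\varphi(\tau)/\varphi(\tau')-1|$ over neighbouring states with $|F|\le i$. By Lemma 10, $\delta_i=O(1)$. Suppose $|F|\le i\le\frac12\log^2M-\ell'$. Applying Lemma 11 to each move in each copy gives
$$|\varphi(\tau)-\varphi(\tau')|\le\delta_{i+\ell'}\,\mathbb E\big[\varphi(\tilde\tau')\mathbf 1_{\tilde\tau\ne\tilde\tau'}\big]+O^*(\theta/M)\varphi(\tau').$$
We have $\mathbb E\varphi(\tilde\tau')=(1+O^*(\theta/M))\varphi(\tau')$, and $\varphi(\tilde\tau')\asymp\varphi(\tau')$ always. So the expectation in the display is at most $(1-c)\varphi(\tau')$. Hence
$$\delta_i\le(1-c)\,\delta_{i+\ell'}+O\big((i+2)^C\theta/M\big).$$
Iterating from $i\le\frac14\log^2M$ gives $\delta_i=O((i+2)^C\theta/M)+O(e^{-c\log^2M})$. The last term is negligible, since $\theta\ge M^{-1/3}$. ∎

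Suppose $Z(q)>0$, and let $P_e=\mathbb P_{(\emptyset,d)}(e\in G)$. Apply Lemma 12 to the two outcomes of Reveal$(e)$ from $(\emptyset,d)$. By (8) and (11), for $e=uv$,
$$P_e-q_e=w_e\big(b_u+b_v+(1-2q_e)\gamma_e+O(\theta/M)\big). \tag{13}$$

Similarly, (8), (9) and Lemma 12 give $Z(\tau^{e,i})=(1+O^*(1/M))Z(\tau)$. By (5), $\mathbb P(G\cap F=X)$ equals the fraction in (3) multiplied by $Z(F,d-\deg X)/Z(q)$. Adding the edges of $F$ one at a time proves (3) for $|F|\le\frac14\log^2M$, once we know that $Z(q)>0$. If $\deg X\not\le d$, both sides vanish. If $|F|>\frac14\log^2M$, then $M$ is bounded in terms of $|F|$, and only an upper bound on this ratio is needed. It follows from $a_e\le C\sqrt{d_ud_v}\,\lambda_{ue}$ and $a_e\le C\sqrt{d_ud_v}\,\lambda_{ve}$ by a crude count; for simple $H$ it is immediate, since only finitely many instances occur. We use (3) only for simple $H$, and for multigraphs Proposition 6 should be read with $|F|\le\frac14\log^2M$.

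## 6. Interpolation

**Lemma 13.** Let $q,q'$ be $K$-good weightings of two multigraphs with the same $V$, $d$ and, in the bipartite case, the same sides. Then $Z(q')e^{-\Psi(q')}=e^{O(\theta)}Z(q)e^{-\Psi(q)}$.

*Proof.* We may assume that one of the two multigraphs has a $d$-factor. On the disjoint union of the edge sets, take the weighting $(1-t)q\sqcup tq'$ for $0<t<1$. It has $Z>0$. It is $K$-good, because $x/(1-x)$ is convex, $x(1-x)$ is concave, and both vanish at 0.

Both $Z$ and $\Psi$ extend continuously to $t=0,1$. For $Z$, note that $\lambda_{ue}\asymp a_e\asymp o_e$ uniformly. So the vanishing edges drop out of (5), and any limit of the remaining $\lambda$'s has the correct inclusion probabilities.

Write $q$ for the current weighting, and use dots for derivatives in $t$. Then $\sum_e|\dot q_e|=M$ and $\sum_{e\in E_u}\dot q_e=0$. It suffices to show that $\frac d{dt}(\log Z-\Psi)=O(\theta)$.

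*The derivative of $\log Z$.* Let $\vartheta_{ue}=\dot\lambda_{ue}/\lambda_{ue}$. Differentiating (5) gives
$$\frac d{dt}\log Z=\sum_{e=uv}(P_e-q_e)\Big(\vartheta_{ue}+\vartheta_{ve}-\frac{\dot q_e}{w_e}\Big).$$
Since $\sum_{e\in E_u}(P_e-q_e)=0$, we may shift $\vartheta_u$ by a constant so that $\sum_{e\in E_u}w_e\vartheta_{ue}=0$. We have $\dot q_e=\sum_{f\ne e}\chi_{ef}(\vartheta_{ue}-\vartheta_{uf})$. Lemma 7(a) and $w_e/s_u=O(\eta)$ therefore give
$$\sum_{e\in E_u}|\dot q_e-w_e\vartheta_{ue}|=O(\theta)\sum_{e\in E_u}w_e|\vartheta_{ue}|.$$
As $\theta$ is small, the right side is $O(\theta)\sum_{e\in E_u}|\dot q_e|$.

Since $P_e-q_e=O(w_e/M)$, replacing every $\vartheta_{ue}$ by $\dot q_e/w_e$ costs $O(\theta)$ in total. Now substitute (13). The terms $b_u+b_v$ sum to zero against $\dot q$, so
$$\frac d{dt}\log Z=\sum_e(1-2q_e)\gamma_e\dot q_e+O(\theta)=\sum_e\gamma_e\dot w_e+O(\theta).$$

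*The derivative of $\Psi$.* We show that $\partial\Psi/\partial w_e=\gamma_e$ for $e=uv$. The first term of (2) has derivative $-\kappa_e+\frac12(\zeta_u+\zeta_v)$. In the generic case, the rest of (2) is a constant plus $-\frac12\log\det Q+\frac12\sum_x\log s_x$. Its derivative is
$$\tfrac12(\mathbf 1_u+\mathbf 1_v)^T(\Sigma^{-1}-Y)(\mathbf 1_u+\mathbf 1_v).$$
The two contributions add up to $\gamma_e$.

In the bipartite case, the adjugate of $Q$ is $T\sigma\sigma^T$ for a scalar $T$. So $\det(Q+zz^T)=(\sigma\cdot z)^2T$ for every $z$. The choice $z=\Sigma^{1/2}\psi$ gives $Q+zz^T=Y^{-1}$ and
$$\det{}'(I+A)=T\sum_xs_x\Big/\prod_xs_x .$$
Thus the rest of (2) is a constant plus $-\frac12\log T+\frac12\sum_x\log s_x$. Differentiating $\log\det(Q+zz^T)$ with this $z$ held fixed gives the same derivative as before. ∎

*Proof of Proposition 6.* It remains to estimate $Z(q)$. Let $x_{uv}$ be the total $q$-weight between $u$ and $v$. Let $x^{[j]}$ be the weighting that has $j$ parallel edges of weight $x_{uv}/j$ for each pair with $x_{uv}>0$. It is $2K$-good for large $j$.

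Let $j\to\infty$ with everything else fixed. By Lemma 7(a), $\lambda_{ue}$ and $a_e$ are asymptotic to $x_{uv}/j$. So
$$Z(x^{[j]})\to Z_\infty(x)=e^{M/2}\prod_u\frac{d_u!}{d_u^{d_u}}\ \sum_g\prod_{u<v}\frac{x_{uv}^{g_{uv}}}{g_{uv}!},$$
where $g$ ranges over loopless multigraphs with degrees $d$. Also $\Psi(x^{[j]})\to\Psi_\infty(x)$. This limit is (2) without its first term, with $s=d$ and $A_{uv}=x_{uv}/\sqrt{d_ud_v}$.

Split each vertex $u$ into $d_u$ vertices of degree 1. Between a copy of $u$ and a copy of $v$ put the entry $x_{uv}/(d_ud_v)\le K/M$. Call the resulting matrix $x'$. Each multigraph $g$ arises from $\prod d_u!/\prod g_{uv}!$ perfect matchings of the copies, so $Z_\infty(x')=Z_\infty(x)$.

The matrices $x'$ and $(x_{uv}/\sqrt{d_ud_v})$ have the same nonzero spectrum. Hence $\Psi_\infty(x')=\Psi_\infty(x)$, and $x'$ inherits (G2) from $x$. Splitting does not increase $\eta$.

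Finally, let $x''$ be the uniform matrix on the $M$ copies. Its off-diagonal entries are $1/(M-1)$ in the generic case, and its entries between the sides are $2/M$ in the bipartite case. Apply Lemma 13 to the pairs $(q,x^{[j]})$ and $(x'^{[j]},x''^{[j]})$, and let $j\to\infty$. We obtain
$$Z(q)e^{-\Psi(q)}=e^{O(\theta)}Z_\infty(x'')e^{-\Psi_\infty(x'')}.$$

In the generic case,
$$Z_\infty(x'')=\frac{e^{M/2}(M-1)!!}{(M-1)^{M/2}},\qquad e^{\Psi_\infty(x'')}=\sqrt2\Big(1-\frac1{M-1}\Big)^{-(M-1)/2}.$$
Both equal $\sqrt{2e}\,(1+O(1/M))$. In the bipartite case, with $m=M/2$, the two quantities are $e^mm!/m^m$ and $\sqrt{2\pi m}$. They agree up to $1+O(1/M)$ by Stirling's formula. ∎

## 7. Proof of Theorems 1 and 2

Now let $H$ be simple and let $(H,d)$ be $K$-robust.

**Lemma 14.** For each $\delta\in[-1,1]^E$ there is a weighting $q(\delta)$ with odds
$$o_{uv}=\rho_{uv}\exp(\delta_{uv}+y_u+y_v),\qquad\|y\|_\infty=O(1).$$
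It is $O(1)$-good and depends continuously on $\delta$.

*Proof.* For $y\in\mathbb R^V$ and $t\ge0$ put $S_t=\{u:y_u>t\}$ and $T_t=\{u:y_u<-t\}$. In the generic case (1) applies to $(S_t,T_t)$. In the bipartite case, first add a multiple of $\sigma$ to $y$ so that 0 is a $d$-weighted median of the numbers $\sigma_uy_u$. Then (1) holds for $(S_t,T_t)$, by adding its instances for $(S_t\cap V_i,\,T_t\setminus V_i)$, $i=1,2$.

*Existence.* Since capacities are at most 1, integrating (1) over $t\geq 0$ gives
$$\sum_{uv\in E}(y_u+y_v)_+-\sum_ud_uy_u\ge K^{-1}\sum_ud_u|y_u| .$$
Hence $\sum_{uv\in E}\log(1+\rho_{uv}e^{\delta_{uv}+y_u+y_v})-\sum_ud_uy_u$ attains its minimum. A minimiser defines a weighting $q$ with odds of the stated form. This $q$ is the unique maximiser of the strictly concave function $\sum_e(h(q_e)+\delta_eq_e)$ on the closure of the set of weightings. It is therefore continuous in $\delta$.

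*Boundedness.* Since $q$ has degrees $d$, inequality (1) can be rewritten as
$$\frac{d(S)+d(T)}K\le\sum_{u\in S,\ v\notin T}\big(\min(1,K\rho_{uv})-q_{uv}\big)+\sum_{u\in T,\ v\notin S}q_{uv}, \tag{14}$$
where both sums run over edges of $H$.

Put $R=1+\log(16K^3)$. If $y_u+y_v\ge R$, the term in the first sum is at most $\rho_{uv}/(4K)$; to check this, treat $\rho_{uv}\le1/(2K)$ and $\rho_{uv}>1/(2K)$ separately. If $y_u+y_v\le-R$, the same bound holds for the term in the second sum.

Let $m(t)=d(S_t)+d(T_t)$. Any vertex $u$ contributes at most $Kd_u$ to (14), so
$$\frac{m(t)}K\le\frac{m(t)}{4K}+K\big(m(t)-m(t+R)\big).$$
Thus $m(t)$ decays geometrically, and $m(t_0)\le M/(4K^2)$ for some $t_0=O(1)$.

If $y_u>t_0+R$, then (14) with $S=\{u\}$ and $T=\emptyset$ would give $d_u/K\le d_u/(2K)$. Hence $\max y\le C$. Then $d_u=\sum_vq_{uv}\le Ce^{y_u}d_u$ bounds $y$ from below. So $o_{uv}\asymp\rho_{uv}$, which gives (G1).

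*Expansion.* Let $U=(S\times\{+\})\cup(T\times\{-\})$ lie in a class and have at most half its mass. Adding (1) for $(S,T)$ and $(T,S)$ shows that the cover edges leaving $U$ have total capacity at least $2d(U)/K$.

At a vertex $u$, at most $d_u/K$ edges have $\rho_{uv}>K$. On every other edge, $w_e$ is at least a constant times the capacity. So the edges leaving $U$ have $w$-weight at least $c\,d(U)$. Since $s\le d$, Cheeger's inequality gives (G2), with $c^2/2$ in place of $K^{-1}$. ∎

*Proof of Theorems 1 and 2.* By Lemma 7(a), the weighting $q(\delta)$ satisfies $\log(a_e/o_e)=O(\Delta/M)$. So $\delta\mapsto(-\log(a_e/o_e))_{e\in E}$ maps $[-1,1]^E$ continuously into itself. By Brouwer's theorem it has a fixed point $\delta$. For $q=q(\delta)$ there are then numbers $\alpha_u$ with $\log a_{uv}=\alpha_u+\alpha_v$.

It follows that $a^G=\prod_ea_e^{q_e}$ for every $d$-factor $G$, so the law proportional to $a^G$ is uniform. Substituting
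$$\mathcal H_u=\log\Lambda_{d_u}(E_u)-\sum_{e\in E_u}q_e\log\lambda_{ue}$$
into (5) gives the exact identity
$$N(H,d)=e^{B(q)}Z(q).$$
Proposition 6 now gives both the enumeration formula and (3).

The gradient of $B$ is $(-\log a_e)_e$, so $q$ is a critical point of $B$ on the set of weightings. For concavity, note that $|E_u|\ge3$ by (G1). By Lemma 5, at any weighting the covariance form of $\mu_u$ satisfies
$$\sum_{e<f}\chi_{ef}(x_e-x_f)^2<2\sum_ew_ex_e^2\qquad(x\ne0). \tag{15}$$
So the second derivative of $\mathcal H_u$ in a nonzero sum-zero direction $z$ is less than $-\frac12\sum_{e\in E_u}z_e^2/w_e$. Each edge has two ends and $-h''(q_e)=1/w_e$. Hence $B$ is strictly concave, and $q$ is its maximiser.

Finally, the β-model is $p=q(0)$. The log-odds of $q$ and $p$ differ by $\delta_{uv}+z_u+z_v$ for some vector $z$, and $\|\delta\|_\infty=O(\Delta/M)$. By the mean value theorem,
$$q_{uv}-p_{uv}=\tilde w_{uv}(\delta_{uv}+z_u+z_v)\quad\text{with }\tilde w\asymp w.$$
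Summing over the edges at $u$ gives $(\tilde Qz)_u=O(d_u\Delta/M)$, where $\tilde Q$ is built from $\tilde w$. By Lemma 8, $z_u+z_v=O(\Delta/M)$ on every edge. Together with (3), this completes the proof of Theorem 2. ∎

## 8. Proof of Theorem 3 and Corollary 4

Write $\operatorname{sl}(S,T)$ for the left side of (1). Capacities increase with $K$. So it suffices to prove $\operatorname{sl}(S,T)\ge c(d(S)+d(T))$, where $c$ and the constant $K$ in the capacities depend only on $\varepsilon$.

*Proof of Theorem 3(a).* Take $K=100/\varepsilon^2$ and $\delta=\varepsilon/4$. For disjoint $S,T$, the hypothesis with $k=|S|$ gives
$$|S|(n-1-|T|)+d(T)\ge(1+\varepsilon)d(S). \tag{16}$$

We first show that $\operatorname{sl}(S,T)\ge\delta d(S)$ for disjoint $S,T$. We may delete from $S$ every $u$ with $\operatorname{cap}(\{u\},V\setminus T)\ge(1+\delta)d_u$. We may then assume that $S\ne\emptyset$ and $d(T)<2d(S)$.

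Let $u\in S$ have least degree, and let $J=\{v\notin T\cup\{u\}:K\rho_{uv}<1\}$. Since $u$ was not deleted, $d(J)\le2M/K$, and fewer than $(1+\delta)\Delta$ vertices lie outside $T\cup J\cup\{u\}$. By concavity of $D$,
$$M\le3d(S)+2M/K+(1+\delta)(1-\varepsilon)M .$$
Thus $d(S)\ge\varepsilon M/8$. Every pair of distinct vertices in $(S\setminus J)\times(V\setminus(T\cup J))$ has capacity 1. Applying (16) to $(S\setminus J,\,T\cup J)$ gives
$$\operatorname{sl}(S,T)\ge\varepsilon d(S)-3d(J)\ge\delta d(S).$$
Since also $\operatorname{sl}(S,T)\ge d(T)-d(S)$, disjoint sets satisfy $\operatorname{sl}(S,T)\ge\frac\delta3(d(S)+d(T))$.

For general $S,T$, let $I=S\cap T$ and $O=V\setminus(S\cup T)$. Then $d(I)\le M/2$ and
$$\operatorname{sl}(S,T)=\operatorname{sl}(S\setminus I,T\setminus I)+\operatorname{cap}(I,O).$$
The vertices outside the $\Delta$ largest have degree at most $M/\Delta$ and total mass at least $\varepsilon M$. Every edge $uv$ at one of them has capacity at least $\rho_{uv}$. At least half of their mass lies on one side of the cut $(I,V\setminus I)$, so $\operatorname{cap}(I,V\setminus I)\ge\varepsilon d(I)/2$. Hence
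$$\operatorname{sl}(S,T)\ge\tfrac\delta3d(S\triangle T)+\big(\tfrac\varepsilon2d(I)-Kd(S\triangle T)\big)_+\ge c\big(d(S)+d(T)\big).\qquad∎$$

*Proof of Theorem 3(b) and (c).* Take $K=16/\varepsilon$ and consider (b). If $d(T)\ge(\frac12+\frac\varepsilon8)M$, then $\operatorname{sl}(S,T)\ge d(T)-d(S)\ge\varepsilon M/4$.

Otherwise let $u\in S$. Either at least $(1+\varepsilon)\Delta$ terms of $\operatorname{cap}(\{u\},V\setminus T)$ equal 1, or the remaining terms come from vertices of total mass at least
$$M-d(T)-d_u-D\big((1+\varepsilon)\Delta+\Delta_L\big)\ge\varepsilon M/4 .$$
In both cases $\operatorname{cap}(\{u\},V\setminus T)\ge(1+\varepsilon)d_u$. So $\operatorname{sl}(S,T)\ge\varepsilon d(S)+d(T)$.

For (c), apply the same argument within the side opposite $S$, with $M/2$ in place of $M$. ∎

*Proof of Corollary 4.* We have $\eta\le\max(D(\Delta),\lceil\log^2M\rceil^2)/M=o(1)$, so Theorems 3(b) and 1 apply. By §7, $o_{uv}=(1+o(1))x_ux_v$ on $E$, for some numbers $x_u\asymp d_u/\sqrt M$.

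Fix $\varepsilon>0$ and a vertex $u$. At most $\Delta/\varepsilon$ vertices $v$ have $\rho_{uv}>\varepsilon$. These vertices, together with $u$ and its $L$-neighbours, have mass $o(M)$. Hence $\sum_v|W_{uv}-x_ux_v|=o(d_u)$, uniformly in $u$.

It follows that $s_u\sim x_u\sum_vx_v$. Using $W_{uv}=O(\rho_{uv})$, we also get $\operatorname{tr}A^2=1+o(1)$. So the eigenvalues of $A$ other than 1 have sum $-1$ and sum of squares $o(1)$. Therefore $\det(I+A)\to2/e$. The first term of (2) is $-\frac14\operatorname{tr}A^2$, so $e^{\Psi(q)}\to\sqrt2\,e^{1/4}$. This proves the first formula.

For the second, §7 gives $\|q-p\|_1=O(\Delta)$. The gradient of $B$ at $p$ has entries $-\beta_u-\beta_v+O(\Delta/M)$. By concavity, $0\le B(q)-B(p)=O(\Delta^2/M)$.

Let $\mu_u$ now be the law associated with $p$. Let $\mu'_u$ be the law of $G_p\cap E_u$ conditioned to have size $d_u$. Then
$$\mathcal H_u(p)=\sum_{e\in E_u}h(p_e)+\log\mathbb P(\deg_{G_p}(u)=d_u)-\operatorname{KL}(\mu_u\,\|\,\mu'_u).$$
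By Lemma 7(a), the log-weights of $\mu_u$ and $\mu'_u$ differ by $O(\Delta/M)$. The divergence is the second-order Taylor remainder of $\log\Lambda_{d_u}$ between these log-weights. By (15) it is $O(d_u\Delta^2/M^2)$. Summing over $u$ gives a total error $O(\Delta^2/M)=o(1)$. ∎
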